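\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\Ann}{\operatorname{Ann}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\qed}{\hfill$\square$\medskip}
\newcommand{\head}[1]{\medskip{\bf #1}}
\newcommand{\rf}[1]{\par\noindent[#1]\ \ }

\begin{document}

\begin{center}
{\huge\bf The least type of a non-unimodal\\[4pt] level $h$-vector}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\bigskip
\noindent ABSTRACT. A non-unimodal level $h$-vector of codimension 3 and type $t$ exists if and only if $t\geq 5$. This answers a question of Zanello, which was open for the types 2, 3 and 4. Moreover, every type $t\geq 5$ allows any number of maxima.\\
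In the second part of the paper we turn to codimension 4. We construct non-unimodal level $h$-vectors of every type $t\geq 2$, and we prove that, in characteristic zero, all Gorenstein $h$-vectors are SI-sequences, hence unimodal. This completes the list of the codimensions and types that force a level $h$-vector to be unimodal.

\bigskip
Unimodality is among the first properties that one tests on the $h$-vector of a level algebra. It holds when both the number of variables and the dimension of the socle are very small, and it fails when they are large. In this paper we find the exact boundary.

We begin with the definitions. Let $k$ be a field of characteristic zero and $R=k[x_1,\dots,x_r]$, with the standard grading. For a graded module $M$, and in particular for an ideal, we write $h_M(j)=\dim_kM_j$. For a numerical function $g$ we put $\Delta g(j)=g(j)-g(j-1)$. A binomial coefficient $\binom{x}{y}$ is zero when $x<y$.

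An artinian graded algebra $A=R/I$ has {\it $h$-vector} $h=(h_0,\dots,h_e)$, where $h_j=h_A(j)$ and $A_e$ is the last non-zero component. We call $e$ the {\it socle degree} and $h_1$ the {\it codimension}. The algebra, or its $h$-vector, is {\it level of type} $t=h_e$ if the socle of $A$ equals $A_e$, and {\it Gorenstein} if in addition $t=1$. An $h$-vector is {\it unimodal} if no strict decrease is followed by a later strict increase. It is an {\it SI-sequence} if it is symmetric and $(\Delta h_j)_{j\leq e/2}$ is the Hilbert function of a standard graded algebra. SI-sequences are unimodal.

We will use {\it inverse systems} (see [IK]). The ring $R$ acts on $S=k[y_1,\dots,y_r]$ by differentiation, and we denote this action by $\circ$. The level algebras of type $t$ and socle degree $e$ are the algebras $R/\Ann(M)$, where $M\subseteq S$ is generated by $t$ independent forms of degree $e$. Their $h$-vectors are given by $h_j=\dim_kM_j$.

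\medskip
In codimension at most 2, all $h$-vectors are unimodal by Macaulay's theorem. Stanley [St] proved that Gorenstein $h$-vectors of codimension 3 are SI-sequences, and Bernstein and Iarrobino [BI] found non-unimodal ones in every codimension $r\geq 5$. In codimension 4, Gorenstein $h$-vectors were known to be SI-sequences when $h_2\leq 7$ [IS] and when $h_4\leq 33$ [MNZ], and to be unimodal when $h_4\leq 34$ [SS]. Both properties were open in general.

The first non-unimodal level $h$-vector of codimension 3, which has type 28, is due to Zanello [Za2]. He also obtained any number $N$ of maxima, with a type that grows with $N$. He asked for the largest $t_0$ such that unimodality holds in codimension 3 for all types $t\leq t_0$ ([Za2], Question 6). Following constructions proposed by Iarrobino, Weiss ([We], Proposition 9.1) gave non-unimodal examples of every type $t\geq 5$ in codimension 3, and of every type $t\geq 3$ in codimension 4. This left the pairs
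$$(r,t)=(3,2),\ (3,3),\ (3,4),\ (4,1),\ (4,2),$$
which to our knowledge have all remained open (see also [Za3], Question 6).

\medskip
We settle all five. First we prove that $t_0=4$, and that any number of maxima already occurs in type 5 (Theorem 5). The same method gives log-concavity for $(r,t)=(3,2)$, the one case left undecided in [Za3], Theorem 5. We then give a non-unimodal example for $(r,t)=(4,2)$, and prove that the Gorenstein $h$-vectors of codimension 4 are exactly the SI-sequences with $h_1=4$ (Theorem 13). In conclusion (Theorem 14):

\begin{quote}
{\it All level $h$-vectors of codimension $r$ and type $t$ are unimodal if and only if $r\leq 2$, or $r=3$ and $t\leq 4$, or $r=4$ and $t=1$.}
\end{quote}

We start from two classical results. The second is Macaulay's theorem [Ma], written for ideals in three variables. To see this form of it, note that a lex-segment of size $\iota$, with $\binom q2<\iota\leq\binom{q+1}2$, generates $\iota+q+1$ monomials in the next degree.

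\head{Lemma 1} ([Ia], Proposition 3.4 and Theorem 4.8 A). {\it Let $M\subseteq S$ be zero or generated by forms of degree $e$, and let $F$ be a generic form of degree $e$. Then, for $0\leq j\leq e$,
$$h_{\langle M,F\rangle}(j)=\min\{h_M(j)+h_R(e-j),\ h_R(j)\}.$$}

\head{Lemma 2.} {\it Let $0\leq\iota_j\leq\binom{j+2}2$ be integers, for $j\geq0$. There is a homogeneous ideal $X\subseteq k[x_1,x_2,x_3]$ with $h_X(j)=\iota_j$ for all $j$ if and only if, for each $j\geq1$, the number $c=\iota_j-\iota_{j-1}$ satisfies $c\geq 0$ and $\iota_j\leq\binom{c+1}2$.}

\medskip
As in [Za2] and [We], our examples in codimension 3 come from adding a generic form to a suitable module. The new ingredient is a set of points that keeps the type independent of the number of maxima.

\head{Example 3.} Let $r=3$, $t\geq 5$ and $N\geq 2$. Put $q=3(N-1)$, choose an integer $a\geq\max\{23q,t\}$, and set
$$e=3a,\qquad u=a-q,\qquad d_0=e-u=2a+q.$$
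For $1\leq i\leq a$, let $\epsilon_i=\max\{0,\lceil (i-u-3)/3\rceil\}$ and $n_i=d_0+2-i-3\epsilon_i$. Consider the points
$$Z=\{(i,j): 1\leq i\leq a,\ 1\leq j\leq n_i\}\subset\mathbb A^2\subset\mathbb P^2,$$
which lie on $a$ parallel lines. The $n_i$ decrease, so $Z$ is the standard lifting of a monomial ideal in two variables. Its Hilbert function $H_Z(d)$ therefore counts the $(i,j)\in Z$ with $i+j-2\leq d$. It follows that $H_Z(d_0)=|Z|$, that
$$H_Z(d)=\binom{d+2}2-\binom{d-a+2}2\qquad(d\leq 2a),$$
and that $\Delta H_Z(d_0-3l-i)=u+3+3l$ for $0\leq l\leq N-2$ and $i=0,1,2$.

We claim that $Z$ is a union of four sets, each imposing independent conditions on the forms of degree $u$. A subset does so if the lines can be ordered in such a way that the $l$-th one carries at most $\max\{0,u+2-l\}$ of its points. Indeed, products of linear forms then give a triangular evaluation matrix. We choose four orders, and each time we remove as many points as this rule allows.

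The first two orders are the natural one. They leave at most $i+3q$ points on line $i$. The third is the reverse order, with the lines $i$ and $i+9q$ interchanged for $1\leq i\leq 5q$. This empties the first $5q$ lines. It leaves at most $17q$ points on each line $i$ with $9q<i\leq 14q$, and at most $4q$ points on every other line. In the fourth order, the lines with $9q<i\leq14q$ come first and the lines with $i\leq5q$ come last. Since $u+2-5q\geq 17q$ and $u+2-(a-5q)\geq 4q$, no point is left, and the claim follows.

Subdividing, we partition $Z$ into $t-1$ non-empty sets $Z_j$, each independent in degree $u$. Let $\ell_P\in S_1$ be the linear form corresponding to a point $P$, and let $M$ be generated by the $t-1$ forms $\sum_{P\in Z_j}\ell_P^e$. For $d\leq d_0$, the space $M_d$ is spanned by all the $\ell_P^d$, so $h_M(d)=H_Z(d)$. For $d\geq d_0$ the $\ell_P^d$ are independent, so $h_M(d)=\sum_jH_{Z_j}(e-d)$, which is non-increasing in $d$.

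Now add a generic form of degree $e$. By Lemma 1, the resulting level algebra of type $t$ has $h_d=\binom{d+2}2$ for $d\leq 2a$, and $h_d=h_M(d)+\binom{e-d+2}2$ for $d\geq 2a$. Between the degrees $2a$ and $d_0$, the increments are $-1,0,1$, repeated $N-1$ times. After degree $d_0$ they are negative. With $T=\binom{2a+2}2$, we obtain
$$h=(1,3,6,\dots,T,\,T-1,\,T-1,\,T,\ \dots,\ T,\,T-1,\,T-1,\,T,\dots,t),$$
which has exactly $N$ maxima.

\medskip
In this example the convexity of $h$ comes from the summand $\binom{e-d+2}2$. The next lemma shows that a similar summand is present wherever $h$ is strictly convex, apart from the initial degrees in which $I$ vanishes.

\head{Lemma 4.} {\it Let $r=3$, and let $A=R/I$ be level of type $t$ and socle degree $e$. Suppose that $2\leq j\leq e$, $I_j\neq 0$ and $\Delta^2h_j>0$. Then there are a graded quotient $B$ of $A$ and a torsion-free graded quotient $Q$ of $R^t$, of rank $s\geq\Delta^2h_j$, such that
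$$h_d=h_B(d)+h_Q(e-d)\qquad\text{for all }d\geq j-2.$$
We have $h_Q(v)\geq\binom{v+2}2$ and $\Delta h_Q(v)\geq v+1$ for all $v\geq 0$. If $s=t-1$, then $B$ is Gorenstein or zero.}

\head{Proof.} Put $u=e-j$. Regrade the inverse system $M$ of $A$ so that its generators have degree 0; thus $h_M(v)=h_{e-v}$. The minimal free resolution of $M$ is dual to that of $A$:
$$0\longrightarrow R(-e-3)\longrightarrow G_2\longrightarrow G_1\longrightarrow R^t\longrightarrow M\longrightarrow 0 .$$
The entries of the leftmost map are the minimal generators of $I$, and a generator of degree $d$ corresponds to a summand of $G_2$ generated in degree $e+3-d$.

Let $G_i'$ be the sum of the summands of $G_i$ generated in degrees $\leq u+2$. Since $I$ has a generator of degree $\leq j$, the image of $R(-e-3)$ meets $G_2'$ only in 0. Hence $G_2'$ injects into $G_1'$. Let $Q=R^t/P$ be the cokernel of $G_1'\to R^t$ modulo its torsion, and let $s=\rk Q$. Then $\rk G_1'\geq\rk G_2'+t-s$, and so
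$$\Delta^2h_j=\Delta^2h_M(u+2)=t-\rk G_1'+\rk G_2'\leq s .$$

Let $M'$ be the image of $P$ in $M$, and let $B=R/\Ann(M')$. All the relations of $M$ of degree $\leq u+2$ lie in $P$, so $M/M'$ and $Q$ agree in those degrees. This gives the formula for $h_d$.

If $\ell$ is a non-zero linear form, then $Q/\ell Q$ is generated in degree 0 and has positive rank over $R/(\ell)$. Therefore $\Delta h_Q(v)=h_{Q/\ell Q}(v)\geq v+1$, and summing gives the bound on $h_Q$. Finally, if $s=t-1$, then $P$ is reflexive of rank one, hence free, and $M'$ is cyclic. \qed

\head{Theorem 5.} {\it Every level $h$-vector of codimension 3 and type $t\leq 4$ is unimodal. For every $t\geq 5$ and every $N\geq 2$, there is a level $h$-vector of codimension 3 and type $t$ with exactly $N$ maxima.}

\head{Proof.} The second statement is Example 3. For the first, suppose that $h$ is not unimodal, and let $j$ be the degree of the first increase that follows a decrease. Then $\Delta h_j>0\geq\Delta h_{j-1}$ and $I_j\neq0$, so Lemma 4 applies. Write $B=R/X$, $u=e-j$ and $c=\Delta h_X(j)$. We have
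$$j+1-c=\Delta h_B(j)=\Delta h_j+\Delta h_Q(u+1)\geq u+3,$$
that is, $j\geq c+u+2$. By Lemma 2,
$$\binom{c+1}2\geq h_X(j)=h_I(j)+h_Q(u)\geq\binom{u+2}2,$$
so $c\geq u+1$. Consequently
$$h_j=\binom{j+2}2-h_X(j)+h_Q(u)\geq\binom{c+u+4}2-\binom{c+1}2+\binom{u+2}2\geq\binom{2u+5}2>4\binom{u+2}2 .$$
But $t$ forms have at most $t\binom{u+2}2$ independent derivatives of order $u$. Hence $t\geq 5$. \qed

In type 2, Lemma 4 gives more.

\head{Corollary 6.} {\it Every level $h$-vector of codimension 3 and type 2 is log-concave, that is, $h_{j-1}^2\geq h_{j-2}h_j$ for $2\leq j\leq e$.}

\head{Proof.} This is clear if $I_j=0$ or $\Delta^2h_j\leq 0$. Otherwise apply Lemma 4, and put $u=e-j$. If $s=2$, then $B=0$ and the three entries are consecutive values of $2h_R$, which is log-concave.

If $s=1$, then $\Delta^2h_j=1$. From $\binom j2\geq h_{j-2}\geq\binom{u+4}2$ we get $j-1\geq e/2$. Since $B$ is zero or Gorenstein of socle degree $\leq e$, its $h$-vector is symmetric and unimodal, so $\Delta h_B(j)\leq 0$. Thus $y=h_{j-1}-h_j\geq\Delta h_Q(u+1)\geq u+2$, and
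$$h_{j-1}^2-h_{j-2}h_j=y(y+1)-h_{j-1}\geq (u+2)(u+3)-2\binom{u+3}2=0 .$$
\qed

In the second part of the paper we take $r=4$. Here a curve can have large degree and small genus, and this lets us lower the type to 2.

\head{Example 7.} Let $t\geq 2$. Choose $\delta\geq\max\{18,t\}$, put $e=3\delta-10$, and let $C\subset\mathbb P^3$ be a union of $\delta$ generic lines. By the theorem of Hartshorne and Hirschowitz [HH],
$$h_{R/I_C}(d)=\min\Big\{\binom{d+3}3,\ \delta(d+1)\Big\}.$$
Hence $C$ imposes independent conditions in all degrees $\geq\delta-4$. Also, $I_C$ contains a non-zero form $g$ of degree $\delta-10$. As no line lies in the plane $x_4=0$, we may assume that $x_4$ does not divide $g$.

The submodule $T\subseteq S$ annihilated by $I_C$ is the sum of $\delta$ rings of binary forms, one for each line. Take generic forms $F_1,\dots,F_t\in T_e$ and a generic form $G\in k[y_1,y_2,y_3]_e$, and let
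$$M=\langle F_1+G,\,F_2,\dots,F_t\rangle .$$

Let $\delta-3\leq v\leq\delta$ and $d=e-v$. The operators in $x_4R_{v-1}$ kill $G$, and $R_{v-1}$ separates the lines. So, for each line, $M_d$ contains the derivatives of order $v-1$ of two generic binary forms of degree $e-1$. Since $2v\geq d+1$, these span all the binary forms of degree $d$, by Lemma 1. Therefore $M_d=T_d+R_v\circ G$.

Suppose that $\theta\in k[x_1,x_2,x_3]_v$ and $\theta\circ G\in T_d$. Then $\theta$ kills $g\circ G$, which is a generic ternary form of degree $2\delta\geq 2v$, and so $\theta=0$. Hence
$$h_d=\delta(d+1)+\binom{v+2}2 .$$
These four entries have increments $-1,0,1$, so $h$ is a non-unimodal level $h$-vector of codimension 4 and type $t$. For instance, $\delta=18$ gives $e=44$ and
$$(h_{26},h_{27},h_{28},h_{29})=(676,675,675,676).$$

\medskip
It remains to treat the Gorenstein case. Such an algebra is defined over a finitely generated field, so we may assume that $k=\mathbb C$. The Weak Lefschetz Property can fail here [Ik], and we work with a weaker notion.

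For a subspace $V$ of a homogeneous component of a graded module $M$, put
$$\eta(V)=\dim V-\dim R_1V .$$
We say that $M$ is {\it expanding up to degree $m$} if $\eta(V)\leq0$ for all $V\subseteq M_j$ and all $j<m$. In that case, the Hilbert function of every graded submodule of $M$ is non-decreasing up to degree $m$.

\head{Lemma 8.} {\it Suppose that $\eta(V)\leq 0$ for all $V\subseteq M_{m-1}$, and that $M$ has no socle in degrees $<m-1$. Then $M$ is expanding up to degree $m$.}

\head{Proof.} Let $j<m-1$, and suppose that $V\subseteq M_j$ is minimal with $\eta(V)>0$. Choose $\ell\in R_1$ with $\ell V\neq0$, and let $V'$ be the kernel of $\ell$ on $V$. Then $\eta(V')\leq 0$ by minimality. As $\ell$ kills $R_1V'$, we get $\eta(\ell V)\geq\eta(V)-\eta(V')>0$. Repeating this, we reach a contradiction in degree $m-1$. \qed

On an expanding module, a matrix of linear forms can play the role of a Lefschetz element. This follows from the theory of non-commutative rank, due to Cohn, Fortin--Reutenauer and others.

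\head{Lemma 9.} {\it Let $\varphi_1,\dots,\varphi_r:V\to V'$ be linear maps of finite-dimensional complex vector spaces, with $\dim\sum_i\varphi_i(W)\geq\dim W$ for all $W\subseteq V$. Then, for some $p\geq1$ and some $p\times p$ matrices $C_i$, the map $\sum_iC_i\otimes\varphi_i$ is injective.}

\head{Proof.} If $\dim V=\dim V'$, this is the equivalence of (3) and (5) in [GGOW], Theorem 1.4. In general, enlarge $V$ to a space of dimension $\dim V'$, extend the $\varphi_i$, and adjoin to them a basis of the space of linear maps that vanish on $V$. The hypothesis still holds. Apply the first case and restrict to $\mathbb C^p\otimes V$. \qed

The next lemma is our main tool. Roughly, it says that an ideal with a small second difference is either small, or close to having a common factor. The Grauert--M\"ulich theorem, on which it rests, was applied to Lefschetz properties in [HMNW]. Estimates of global sections by splitting types go back to Le Potier and Simpson (see [HL], Chapter 3).

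\head{Lemma 10.} {\it Let $r=4$, and let $X\subseteq R$ be a homogeneous ideal such that $R/X$ is expanding up to degree $m$. Then $\Delta^2h_X(m)\geq0$. For any integer $c\geq\Delta^2h_X(m)$ we have $h_X(m)\leq\binom{c+2}3$ and $h_X(m-1)\leq\binom{c+1}3$, and at least one of the following holds.

{\rm a)} There are positive integers $b_i\leq(c+1)/2$ (possibly none), with $\sum b_i\leq c$, such that
$$h_X(m)\leq\sum\binom{b_i+2}3,\qquad h_X(m-1)\leq\sum\binom{b_i+1}3,\qquad \Delta h_X(m)\leq\sum\binom{b_i+1}2 .$$

{\rm b)} We have $c=b+b'$ with $b'\geq0$ and $b\geq b'+2$, and there is a non-zero form $f$ of degree $m+1-b$ such that, for all $\lambda\geq1$,
$$h_{X\cap(f)}(m-1+\lambda)\geq h_X(m-1)+\lambda\Delta h_X(m)+(b+1)\binom\lambda2+\binom\lambda3-\binom{b'+1}3-\lambda\binom{b'+1}2 .$$}

\head{Proof.} Let $H=\{z=0\}\subset\mathbb P^3$ be a generic plane and $L\subset H$ a generic line. For a torsion-free sheaf $\cF$ on $\mathbb P^3$, the restriction $\cF_H$ is torsion-free and $\cF_L\cong\bigoplus\cO_L(b_i-1)$. We call the $b_i$ the {\it splitting numbers} of $\cF$, and we put
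$$w(\cF)=\sum b_i=\chi(\cF_L)=\rk\cF+c_1(\cF).$$
If $\cF$ is globally generated, then all the $b_i$ are positive. The restriction sequences give
\begin{equation}
h^0(\cF(l))\leq h^0(\cF(l-1))+h^0(\cF_H(l)),\qquad h^0(\cF_H(l))\leq h^0(\cF_H(l-1))+h^0(\cF_L(l)),
\end{equation}
and therefore
\begin{equation}
h^0(\cF_H)\leq\sum\binom{b_i+1}2,\qquad h^0(\cF(l))\leq\sum\binom{b_i+l+2}3 .
\end{equation}

Let $P$ be the module presented by the generators of $X$ of degree $\leq m$ and by their relations of degree $\leq m$. Let $E$ be $P$ modulo its torsion. The natural map $\pi:E\to X$ is bijective in degrees $\leq m$. The sheaf $\cE$ associated to $E(m)$ is torsion-free and globally generated. We have $E_{m+l}\subseteq H^0(\cE(l))$, and $\pi$ induces a map $\cE\to\cO(m)$.

\medskip
{\it Step 1: the growth of $E$.} By Lemma 9, for a suitable $p$, a generic $p\times p$ matrix $\Lambda$ of linear forms is injective on $(R/X)^p_{m-2}$ and on $(R/X)^p_{m-1}$. (Block diagonal matrices give a common $p$ for the two degrees.) Let $\cU$ be the cokernel of $\Lambda:\cO(-1)^p\to\cO^p$, and let $\cV=\cU_H$. The sheaf $\cV$ is supported on the curve $\det\Lambda=z=0$. By genericity, this curve meets the support of the torsion of $P$ in a finite set.

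As $\Lambda$ is injective on $\cE^p$ and on $\cE_H^p$, the form $z$ is injective on $\cE\otimes\cU$, and
$$\chi(\cE(l)\otimes\cV)=p\,w(\cE(l)).$$
Let $Y_l$ be the image of $E_{m+l}^p$ in $H^0(\cE(l)\otimes\cU)$. It is a quotient of $E^p_{m+l}/\Lambda E^p_{m+l-1}$, so
\begin{equation}
\dim Y_l\leq p\,\Delta h_E(m+l),\qquad\text{with equality for }l=-1,0 .
\end{equation}
To see the equality, let $j=m-1$ or $m$. An element of $E_j^p=X_j^p$ that maps to zero also vanishes in $H^0(\cU(j))=R_j^p/\Lambda R_{j-1}^p$. It therefore lies in $\Lambda X_{j-1}^p$, by the choice of $\Lambda$.

We claim that $Y_l\to H^0(\cE(l)\otimes\cV)$ is onto for $l\geq 0$. The presentation of $P(m+l)$ gives sheaves $\cF_1\to\cF_0$, both direct sums of line bundles $\cO(j)$ with $j\geq0$. The linear resolution of $\cV$ on $H$ shows that, for $j\geq0$, we have $H^1(\cV(j))=0$ and $R_j^p\to H^0(\cV(j))$ is onto. The kernel of $\cF_0\otimes\cV\to\cE(l)\otimes\cV$ contains the image of $\cF_1\otimes\cV$, with a quotient of finite length. Since all these sheaves are supported on a curve, that kernel has no $H^1$. The claim follows.

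The subspace $zY_{l-1}\cong Y_{l-1}$ of $Y_l$ maps to zero in $H^0(\cE(l)\otimes\cV)$. Hence
\begin{equation}
\dim Y_l-\dim Y_{l-1}\geq p\,w(\cE(l))\qquad(l\geq0).
\end{equation}
For $l=0$, (3) and (4) give
$$0\leq w(\cE)\leq\Delta^2h_X(m)\leq c .$$
Together with (2) and the superadditivity of $\binom{x+2}3$ and $\binom{x+1}3$ for $x\geq 0$, this proves the first three assertions.

\medskip
{\it Step 2: case {\rm a)}.} Suppose that $\pi$ factors through a torsion-free quotient $\cF$ of $\cE$ whose splitting numbers are all $\leq(c+1)/2$. Their sum is at most $w(\cE)\leq c$, and the first two inequalities of a) follow from (2).

As in the proof of (3), the space $X_m^p/\Lambda X_{m-1}^p$ embeds in $H^0(\cF\otimes\cU)$. The sheaves $\cF\otimes\cU$ form a flat family over the matrices with $\det\Lambda\neq0$. Specializing $\Lambda$ to $z$ times the identity, we get by semicontinuity
$$p\,\Delta h_X(m)\leq h^0(\cF\otimes\cU)\leq p\,h^0(\cF_H).$$
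By (2), a) holds.

\medskip
{\it Step 3: case {\rm b)}.} Suppose now that there is no such $\cF$. Then $\cE$ has a splitting number $>(c+1)/2$. Hence so does one of the factors of its Harder--Narasimhan filtration for slope stability. Let these factors have ranks $\rho_i$ and slopes $\nu_i-1$, where $\nu_1>\nu_2>\cdots$. The last factor is globally generated, so all the $\nu_i$ are $\geq1$. Also, $\sum\rho_i\nu_i=w(\cE)\leq c$.

By the Grauert--M\"ulich theorem ([HL], Theorem 3.0.1), consecutive splitting numbers of a slope-semistable torsion-free sheaf differ by at most 1. So the splitting numbers of a factor of rank $\rho_i\geq2$ are at most
$$\nu_i+\frac{\rho_i-1}2\leq\frac c{\rho_i}+\frac{\rho_i-1}2\leq\frac{c+1}2,$$
where we used $2\leq\rho_i\leq c$. Thus some factor has rank one and $\nu_i>(c+1)/2$. It must be the first one, since $\sum\rho_i\nu_i\leq c$. We obtain an exact sequence
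$$0\longrightarrow\cN\longrightarrow\cE\longrightarrow\cG\longrightarrow0,$$
where $\cN$ has rank one, $b=w(\cN)>(c+1)/2$, and $\cG$ is torsion-free and globally generated. Put $b'=c-b$. Then $0\leq w(\cG)\leq b'\leq b-2$.

The map $\pi$ does not vanish on $\cN$, for otherwise we could take $\cF=\cG$. It is therefore injective on $\cN$, and it extends to $\cN^{**}=\cO(b-1)\to\cO(m)$. This extension is the multiplication by a non-zero form $f$ of degree $m+1-b$. The kernel of $E_{m-1+\lambda}\to H^0(\cG(\lambda-1))$ thus injects into $X\cap(f)$, and
$$h_{X\cap(f)}(m-1+\lambda)\geq h_E(m-1+\lambda)-h^0(\cG(\lambda-1)).$$
By (3) and (4),
$$h_E(m-1+\lambda)\geq h_X(m-1)+\lambda\Delta h_X(m)+\sum_{i=0}^{\lambda-1}\sum_{l=1}^iw(\cE(l)).$$
By (1) and (2),
$$h^0(\cG(\lambda-1))\leq\binom{b'+1}3+\lambda\binom{b'+1}2+\sum_{i=0}^{\lambda-1}\sum_{l=1}^iw(\cG(l)).$$
Since $w(\cE(l))-w(\cG(l))=b+l$, the two double sums differ by $(b+1)\binom\lambda2+\binom\lambda3$. This proves b). \qed

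From now on, $A=R/I$ is a Gorenstein algebra of socle degree $e$, with $r=4$. We allow $I$ to contain linear forms. Put
$$d_n=\max\{\eta(V):V\subseteq A_{n-1}\}\geq 0 .$$
Fix $n$ with $1\leq n\leq e/2$, and put $u=e+1-n>n$. Let $W\subseteq A_{n-1}$ be minimal among the subspaces with $\eta(W)=d_n$. Define an ideal $J\supseteq I$ by
$$(J/I)_j=R_{j-n+1}W\quad(j\geq n-1),\qquad (J/I)_j=\{g\in A_j:R_{n-1-j}\,g\subseteq W\}\quad(j<n-1).$$
Finally, let $K=I:J$ and $B=R/K$. By Gorenstein duality, multiplication gives perfect pairings $B_j\times(J/I)_{e-j}\to A_e$. In particular, $B_u$ is dual to $W$ and $B_{u-1}$ is dual to $R_1W$, so that
$$h_B(u)=\dim W\leq h_J(n-1),\qquad \Delta h_B(u)=d_n=-\Delta h_{J/I}(n).$$

\head{Lemma 11.} {\it The algebra $R/J$ is expanding up to degree $n$, the algebra $B$ is expanding up to degree $u$, and $J\subseteq K$.}

\head{Proof.} If $W\subseteq W'\subseteq A_{n-1}$, then in $R/J$ we have $\eta(W'/W)=\eta(W')-\eta(W)\leq0$. By construction, $R/J$ has no socle in degrees $<n-1$. So Lemma 8 gives the first assertion.

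If $V\subseteq B_{u-1}$, then the subspace $W'=(R_1V)^\perp$ of $W$ satisfies $R_1W'\subseteq V^\perp$. Hence $\eta(W')\geq\eta(W)+\eta(V)$, and $\eta(V)\leq0$. Since $J/I$ has no minimal generators of degree $>n-1$, the algebra $B$ has no socle in degrees $<u$. So Lemma 8 gives the second assertion.

Now let $W'$ and $W''$ be the kernel and the image of $W\to B_{n-1}$. Then
$$\eta(W)\leq\eta(W')+\eta(W'')\leq\eta(W'),$$
and $W'=W$ by minimality. Thus $J_{n-1}\subseteq K$. The inclusion follows in higher degrees by the definition of $J$, and in lower degrees because $B$ has no socle there. \qed

\head{Proposition 12.} {\it We have $\Delta^2h_B(m)\leq0$ for $n\leq m\leq u$. Consequently, $h_{n-1}\leq h_n$ and $d_n\leq d_{n+1}$. In particular, the $h$-vector of $A$ is unimodal.}

\head{Proof.} Suppose that $\Delta^2h_B(m)>0$. Since $\Delta^2h_R(m)=m+1$, we may apply Lemma 10 to $X=K$ with $c=m$.

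In case a),
$$2h_K(m)\leq\frac{m(m+3)(m+5)}{12}<\binom{m+3}3,$$
that is, $h_K(m)<h_B(m)$. This is impossible, because Lemma 11 gives
$$h_B(m)\leq h_B(u)\leq h_J(n-1)\leq h_K(m).$$

In case b), the form $f$ has degree $a=b'+1$. Take $\lambda=a+1$. As $b+1>a-1$, we have $(b+1)\binom{a+1}2>(a+1)\binom a2$, and so
$$h_{K:f}(m)=h_{K\cap(f)}(m+a)>h_K(m)+a\,\Delta h_K(m).$$
Thus the submodule $D=(K:f)/K$ of $B$ satisfies $h_D(m)>a\,\Delta h_K(m)$. On the other hand, $D_u$ is orthogonal to the image of $fJ_{n-1-a}$ in $W$. Therefore
$$h_D(m)\leq h_D(u)\leq h_J(n-1)-h_J(n-1-a)\leq h_K(n-1)-h_K(n-1-a)\leq a\,\Delta h_K(m).$$
Here the first inequality holds because $B$ is expanding. The third holds because $K/J$ is a submodule of the expanding module $R/J$. The last holds because $\Delta^2h_K\geq0$ up to degree $u$, by Lemma 10. This contradiction proves the first assertion.

Using the submodule $K/J$ once more, we get
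$$\Delta h_n=\Delta h_{R/J}(n)-d_n\geq\Delta h_B(n)-\Delta h_B(u)\geq0 .$$
Since $n\leq e/2$ was arbitrary and $h$ is symmetric, $h$ is unimodal. Finally,
$$d_n=\Delta h_B(u)\leq\Delta h_B(u-1)=\eta(R_1W)\leq d_{n+1}.$$
\qed

We now strengthen unimodality to the SI property. The idea of passing to the Gorenstein algebra $R/(I:f)$ comes from [Za1] and [MNZ], where $f$ is a true common factor.

\head{Theorem 13.} {\it In characteristic zero, a sequence $(1,4,h_2,\dots,h_e)$ is a Gorenstein $h$-vector if and only if it is an SI-sequence.}

\head{Proof.} Every SI-sequence is a Gorenstein $h$-vector, by [Ha]. For the converse, put
$$\iota_j=\Delta h_I(j)=\binom{j+2}2-\Delta h_j .$$
By Proposition 12, $0\leq\iota_j\leq\binom{j+2}2$ for $j\leq e/2$. Fix $n$ with $2\leq n\leq e/2$, and let $c=\iota_n-\iota_{n-1}$. By Lemma 2, it suffices to prove that $c\geq0$ and $\iota_n\leq\binom{c+1}2$. If $c>n$, this follows from $\iota_{n-1}\leq\binom{n+1}2\leq\binom c2$. So assume that $c\leq n$.

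Let $W$, $J$, $K$, $B$ and $u$ be as above. Then
$$\iota_n=\Delta h_J(n)+d_n .$$
Since $R_1(J/I)_{n-2}\subseteq W$, we have $\Delta^2h_{J/I}(n)\leq d_{n-1}-d_n\leq0$, by Proposition 12. Hence $\Delta^2h_J(n)\leq c$, and Lemma 10 applies to $X=J$ with $m=n$. In particular, $c\geq0$.

\medskip
{\it Case {\rm a)}.} For any quotient $B$ of $R$, we have $u\,h_B(u)\leq(u+3)h_B(u-1)$. (Pass to an initial ideal, and count the pairs of standard monomials $(\mu,x_i\mu)$, each weighted by the exponent of $x_i$ in $x_i\mu$.) Therefore
$$d_n=\Delta h_B(u)\leq\frac3{u+3}\,h_B(u)\leq\frac3{u+3}\sum\binom{b_i+1}3\leq\sum\binom{b_i}2,$$
and
$$\iota_n\leq\sum\binom{b_i+1}2+\sum\binom{b_i}2=\sum b_i^2\leq\binom{c+1}2 .$$

\medskip
{\it Case {\rm b)}.} We first check that $\Delta^2h_B(l)\leq c$ for $1\leq l\leq u$. Suppose that $s=\Delta^2h_B(l)>0$. Lemma 10, applied to $K$, gives $s\leq l+1$ and $h_K(l)\leq\binom{l+3-s}3$. Thus
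$$\binom{s+2}3\leq h_B(l)\leq h_B(u)\leq h_J(n-1)\leq\binom{c+1}3,$$
and $s<c$. Now take $\lambda=\lfloor b'/2\rfloor+1$. What we just checked implies
\begin{equation}
h_B(u)-h_B(u-\lambda)\geq\lambda d_n-c\binom\lambda2 .
\end{equation}

By duality, $h_{J/I}(n-1+\lambda)=h_B(u-\lambda)$. Hence
$$h_{I\cap(f)}(n-1+\lambda)\geq h_{J\cap(f)}(n-1+\lambda)-h_B(u-\lambda).$$
Also,
$$h_{I\cap(f)}(n-1)\leq h_I(n-1)=h_J(n-1)-h_B(u).$$
Let $\Theta=h_{I\cap(f)}(n-1+\lambda)-h_{I\cap(f)}(n-1)$. Subtracting, and using (5) and Lemma 10 b), we get
\begin{equation}
\Theta\geq\lambda\iota_n+(b+1-c)\binom\lambda2+\binom\lambda3-\binom{b'+1}3-\lambda\binom{b'+1}2 .
\end{equation}

Let $a=\deg f=n+1-b$, so that $a\geq b'+1\geq\lambda$. The algebra $A'=R/(I:f)$ is zero or Gorenstein of socle degree $e-a$. Its $h$-vector is symmetric, and it is unimodal by Proposition 12. Since $2(b-2)+\lambda\leq e-a$, we have $h_{A'}(b-2)\leq h_{A'}(b-2+\lambda)$. As $I\cap(f)=f\cdot(I:f)$ and $n-1-a=b-2$, this means that
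\begin{equation}
\Theta\leq\binom{b+1+\lambda}3-\binom{b+1}3=\lambda\binom{b+1}2+(b+1)\binom\lambda2+\binom\lambda3 .
\end{equation}

Comparing (6) and (7) gives
$$\iota_n\leq\binom{b+1}2+\binom{b'+1}2+\frac1\lambda\binom{b'+1}3+\frac{(\lambda-1)c}2 .$$
We have $(b'+1)/2\leq\lambda\leq b'/2+1$ and $c\leq2b$. So the last two terms add up to at most $(b')^2/3+bb'/2\leq bb'$. Hence
$$\iota_n\leq\binom{b+1}2+\binom{b'+1}2+bb'=\binom{c+1}2,$$
as required. \qed

We can now collect our results.

\head{Theorem 14.} {\it In characteristic zero, all level $h$-vectors of codimension $r$ and type $t$ are unimodal if and only if $r\leq2$, or $r=3$ and $t\leq4$, or $r=4$ and $t=1$.}

\head{Proof.} The case $r\leq2$ is classical. The case $r=3$ is Theorem 5, and the case $r=4$ follows from Example 7 and Theorem 13. For $r\geq5$ and $t=1$, non-unimodal examples are given in [BI]. For $r\geq5$ and $t\geq2$, add $y_5^e+\dots+y_r^e$ to one generator of the module of Example 7. This increases each of $h_1,\dots,h_{e-1}$ by $r-4$, and so preserves both the type and the non-unimodality. \qed

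\head{Remark 15.} i). The unimodality statement of Theorem 5 and Corollary 6 hold over any field. Their proofs are unchanged if the inverse system is replaced by the graded dual of $A$.

ii). In the proof of Theorem 13, characteristic zero is used through the results quoted in Lemmas 9 and 10, notably the Grauert--M\"ulich theorem, which can fail in characteristic $p$. We do not know whether Theorem 13 remains true there.

\bigskip\bigskip
\noindent{\bf\huge References}
\bigskip

\rf{BI} D. Bernstein and A. Iarrobino: {\it A nonunimodal graded Gorenstein Artin algebra in codimension five}, Comm. Algebra 20 (1992), 2323--2336.

\rf{GGOW} A. Garg, L. Gurvits, R. Oliveira and A. Wigderson: {\it Operator scaling: theory and applications}, Found. Comput. Math. 20 (2020), 223--290; arXiv:1511.03730.

\rf{Ha} T. Harima: {\it Characterization of Hilbert functions of Gorenstein Artin algebras with the weak Stanley property}, Proc. Amer. Math. Soc. 123 (1995), 3631--3638.

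\rf{HMNW} T. Harima, J. Migliore, U. Nagel and J. Watanabe: {\it The Weak and Strong Lefschetz properties for Artinian $K$-algebras}, J. Algebra 262 (2003), 99--126.

\rf{HH} R. Hartshorne and A. Hirschowitz: {\it Droites en position g\'en\'erale dans l'espace projectif}, Lecture Notes in Math. 961, Springer (1982), 169--188.

\rf{HL} D. Huybrechts and M. Lehn: {\it The Geometry of Moduli Spaces of Sheaves}, second edition, Cambridge Univ. Press (2010).

\rf{Ia} A. Iarrobino: {\it Compressed algebras: Artin algebras having given socle degrees and maximal length}, Trans. Amer. Math. Soc. 285 (1984), 337--378.

\rf{IK} A. Iarrobino and V. Kanev: {\it Power Sums, Gorenstein Algebras, and Determinantal Loci}, Lecture Notes in Math. 1721, Springer (1999).

\rf{IS} A. Iarrobino and H. Srinivasan: {\it Artinian Gorenstein algebras of embedding dimension four: components of $\mathbb P\mathrm{Gor}(H)$ for $H=(1,4,7,\dots,1)$}, J. Pure Appl. Algebra 201 (2005), 62--96.

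\rf{Ik} H. Ikeda: {\it Results on Dilworth and Rees numbers of Artinian local rings}, Japan. J. Math. 22 (1996), 147--158.

\rf{Ma} F.S. Macaulay: {\it Some properties of enumeration in the theory of modular systems}, Proc. London Math. Soc. 26 (1927), 531--555.

\rf{MNZ} J. Migliore, U. Nagel and F. Zanello: {\it A characterization of Gorenstein Hilbert functions in codimension four with small initial degree}, Math. Res. Lett. 15 (2008), 331--349.

\rf{SS} S. Seo and H. Srinivasan: {\it On unimodality of Hilbert functions of Gorenstein Artin algebras of embedding dimension four}, arXiv:1011.2732.

\rf{St} R. Stanley: {\it Hilbert functions of graded algebras}, Adv. Math. 28 (1978), 57--83.

\rf{We} A.J. Weiss: {\it Some New Non-Unimodal Level Algebras}, Ph.D. thesis, Tufts University (2007); arXiv:0708.3354.

\rf{Za1} F. Zanello: {\it Stanley's theorem on codimension 3 Gorenstein $h$-vectors}, Proc. Amer. Math. Soc. 134 (2006), 5--8.

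\rf{Za2} F. Zanello: {\it A non-unimodal codimension 3 level $h$-vector}, J. Algebra 305 (2006), 949--956; arXiv:math/0505678.

\rf{Za3} F. Zanello: {\it Log-concavity of level Hilbert functions and pure $O$-sequences}, J. Commut. Algebra 16 (2024), No. 2; arXiv:2210.09447.

\end{document}
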